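\documentclass[10pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Generators for rings of orthogonal modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since Igusa's work on genus two, graded rings of modular forms for orthogonal groups of signature $(2,n)$ have been determined one group or one tower of lattices at a time. We prove bounds for all arithmetic groups at once. Whatever the lattice and the level, the ring is generated in weights $O(n^{9}\log^{4}n)$, and no bound linear in $n$ is possible. The main step is a lower bound for the degrees of subvarieties of the modular variety. It comes from a systolic inequality on the automorphic circle bundle. We also show that the least possible number of generators is $\exp(\frac14 n^{2}\log n+O(n^{2}))$, that the $A_{1}$-tower has this rate of growth, and that for each $r$ only finitely many conjugacy classes of groups have a ring with at most $n+r$ generators.
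\end{abstract}

\section{Introduction}
We fix a real vector space $V$ with a symmetric bilinear form $(\cdot,\cdot)$ of signature $(2,n)$, where $n\geq 3$. The set
\[\{Z\in V\otimes\C\,|\,(Z,Z)=0\,,\,(Z,\overline{Z})>0\}\]
has two components. One of them is called $\cD^{\bullet}$, and $\cD=\cD^{\bullet}/\C^{\times}$ is the associated Hermitian symmetric domain. For an integral lattice $L\subseteq V$ of full rank, $\Orth(L)^{+}$ is the group of isometries of $L$ which preserve $\cD^{\bullet}$. By an \textit{arithmetic group} we mean a subgroup $\Gamma$ of finite index in some $\Orth(L)^{+}$.

\begin{definition}
A \textit{modular form} of weight $k$ for $\Gamma$ is a $\Gamma$-invariant holomorphic function on $\cD^{\bullet}$ which is homogeneous of degree $-k$. These functions form a space $\cM_{k}(\Gamma)$, and
\[\cA(\Gamma)=\bigoplus_{k\geq 0}\cM_{k}(\Gamma)\]
is a finitely generated ring \cite{BB}. Given a minimal homogeneous system of generators, we write $\beta(\Gamma)$ for its largest weight and $\nu(\Gamma)$ for its cardinality. Neither number depends on the system.
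\end{definition}

Forms with a character are covered as well, because the commutator subgroup of $\Gamma$ is again arithmetic. The basic problem of the subject is to find generators and relations for $\cA(\Gamma)$. The known results fall into three classes.

\begin{description}
\item[Explicit rings.] The first example is Igusa's ring of Siegel modular forms of genus two \cite{Ig}. Further cases were settled in \cite{DK}, \cite{Vi} and \cite{HU}, among others. Woitalla \cite{Wo} treated the $A_{1}$-tower
\[L_{n}=U\perp U\perp (n-2)A_{1}(-1)\]
for $3\leq n\leq 6$ by restriction from one lattice to the next. Here $U$ is the hyperbolic plane. Wang and Williams \cite{WW} gave a uniform treatment of $25$ groups attached to root systems.
\item[Free algebras.] We always have $\nu(\Gamma)\geq n+1$, with equality if and only if the ring is free. Vinberg and Shvartsman \cite{VS} proved that equality forces $n\leq 10$. Wang \cite{Wa} characterized freeness by a Jacobian criterion. Li and Wang \cite{LW} recently showed that only finitely many conjugacy classes of groups have a free ring.
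\item[Bounds for the weights.] For modular curves there are small bounds which do not depend on the level, see \cite{Ru} and \cite{VZ}. In higher dimension one can apply Fujino's effective freeness theorem \cite{Fu2} to the Baily--Borel compactification. This needs a line bundle, so the weight has to be divisible by the orders of all automorphy factors at elliptic fixed points. The resulting bound for $\beta(\Gamma)$ has size $e^{(1+o(1))n}$.
\end{description}

We ask what the generators look like for an arbitrary group: how large their weights can be, and how many of them there are. The difficulty lies in the torsion of $\Gamma$. Degrees of subvarieties are rational numbers whose denominators are only known to be exponentially bounded, and we have to show that such degrees cannot be very small. We use three ingredients.
\begin{enumerate}[(i)]
\item The first is arithmetic. On the circle bundle of weight one, a rotation of prime order $q>n+3$ moves every point by a distance which is bounded below by an inverse polynomial in $n$ and $q$.
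\item The second is Gromov's systolic inequality \cite{Gr}, in the form of a width inequality with Nabutovsky's linear constant \cite{Na}. We apply it to the quotient of the circle bundle by this rotation.
\item The third is the method of Angehrn and Siu, as extended to log canonical pairs by Fujino. It turns bounds for degrees into modular forms.
\end{enumerate}

Section 2 collects what we need about the Baily--Borel compactification. In section 3 we combine (i) and (ii) to estimate degrees. Section 4 adds (iii) and proves our main theorem.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that the following holds for all $n\geq 3$, with $b_{n}=Cn^{9}(\log n)^{4}$.
\begin{enumerate}[(a)]
\item For every arithmetic group $\Gamma$ of signature $(2,n)$, the ring $\cA(\Gamma)$ is generated in weights at most $b_{n}$. The relations among minimal generators are generated in weights at most $2b_{n}$. More generally, the $i$-th syzygies are generated in weights at most $(i+1)b_{n}$.
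\item There is an arithmetic group of signature $(2,n)$ with $\beta(\Gamma)\geq cn\log\log n$.
\end{enumerate}
\end{theorem}

We know of no earlier polynomial bound. The exponent $9$ is surely not optimal, and we have not determined the true order of growth between (a) and (b). Lower bounds for volumes of subvarieties in terms of the injectivity radius go back to Hwang and To \cite{HT}. For torsion-free ball quotients of large systole, such bounds were combined with the method of Angehrn and Siu in \cite{Me}. Our quotients have cusps and large finite stabilizers, and we use no information on their injectivity radius.

Finally, in section 5 we count generators.

\begin{theorem}\label{count}
\begin{enumerate}[(a)]
\item As $\Gamma$ ranges over all arithmetic groups of signature $(2,n)$,
\[\min_{\Gamma}\nu(\Gamma)=\exp\left(\tfrac14 n^{2}\log n+O(n^{2})\right).\]
The same formula holds for $\nu(\Orth(L_{n})^{+})$ along the $A_{1}$-tower.
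\item Let $r$ be an integer. Up to conjugation in $\Orth(V)$, and counting all $n\geq 3$ together, only finitely many arithmetic groups satisfy $\nu(\Gamma)\leq n+r$.
\end{enumerate}
\end{theorem}

The case $r=1$ of (b) is the finiteness result of \cite{LW} quoted above. As in \cite{VS}, our lower bound comes from the local ring at a zero-dimensional cusp. The matching upper bound uses Theorem \ref{main}.

\section{The Baily--Borel compactification}
From now on $\Gamma\leq\Orth(L)^{+}$ is arithmetic and $N=n+2$. The letters $c,C$ denote positive absolute constants which may change from line to line. With Euler's function $\varphi$ we put
\[m=\max\{j\,|\,\varphi(j)\leq N\}\quad,\quad M=\operatorname{lcm}\{j\,|\,\varphi(j)\leq N\}\,.\]
Then $N<m\leq M$, no prime factor of $M$ exceeds $N+1$, and
\begin{equation}\label{landau}
cN\log\log N\leq m\leq CN\log\log N\,.
\end{equation}
The upper bound is Landau's estimate for $\varphi$. For the lower bound, multiply the product of the primes up to $\frac12\log N$ by a power of $2$ so that $\varphi$ lies between $N/2$ and $N$, and use Mertens' formula.

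Let $Y=\operatorname{Proj}\cA(\Gamma)$ and let $\cC$ be the complement of the vertex in $\operatorname{Spec}\cA(\Gamma)$. By \cite{BB}, in the form given in \cite[Section 2]{Lo}, we have
\[\cC=\Gamma\backslash\Big(\cD^{\bullet}\sqcup\bigsqcup_{I}\cD_{I}^{\bullet}\Big)\quad,\quad Y=\cC/\C^{\times}\,.\]
Here $I$ runs through the rational isotropic lines and planes, and $\cD_{I}^{\bullet}$ is the image of $\cD^{\bullet}$ in $(V/I^{\perp})\otimes\C$. It consists of nonzero vectors. Lines give the zero-dimensional cusps and planes give the boundary curves of $Y$.

For an odd prime $\ell$, the kernel $\Gamma_{\ell}$ of $\Gamma\to\operatorname{GL}(L/\ell L)$ is neat. We denote its spaces by $Y_{\ell}$ and $\cC_{\ell}$. Their quotients by $G_{\ell}=\Gamma/\Gamma_{\ell}$ are $Y$ and $\cC$. There is an ample line bundle $\lambda$ on $Y_{\ell}$ with $H^{0}(Y_{\ell},\lambda^{k})=\cM_{k}(\Gamma_{\ell})$, and $\cC_{\ell}$ is the associated $\C^{\times}$-bundle.

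For $y\in Y$ let $e(y)$ be the order of the stabilizer in $\C^{\times}$ of a point of $\cC$ above $y$. This is also the order of the character by which the stabilizer in $G_{\ell}$ of a point of $Y_{\ell}$ above $y$ acts on the fibre of $\lambda$.

\begin{lemma}\label{index}
We have $\varphi(e(y))\leq N$ for all $y\in Y$. On the boundary $e(y)$ divides $12$.
\end{lemma}
\begin{proof}
A primitive $e(y)$-th root of unity is an eigenvalue of some $\gamma\in\Gamma$ acting on $V$ or on $V/I^{\perp}$. This action is given by a rational matrix of size $N$ in the first case and of size at most $2$ in the second.
\end{proof}

Thus $\lambda^{M}$ descends to an ample line bundle on $Y$. We regard $\lambda$ as a $\Q$-Cartier class on $Y$. For an irreducible closed subvariety $W$ of dimension $d$ we put
\[\deg W=\lambda^{d}\cdot W\in\Q_{>0}\quad,\quad \vol(\Gamma)=\deg Y\,.\]

Choose a smooth projective toroidal compactification $\overline{X}\to Y_{3}$ with normal crossing boundary $E$. By Mumford \cite{Mu}, $K_{\overline{X}}+E$ is the pullback of $n\lambda$. Hence $Y_{3}$ is log canonical (lc) with $K_{Y_{3}}=n\lambda$, compare \cite[Section 3]{Al}. Each boundary curve is the image of a component of $E$, so it is an lc centre. Write $\pi_{3}:Y_{3}\to Y$ for the quotient map and define the branch divisor $B$ by $K_{Y_{3}}=\pi_{3}^{*}(K_{Y}+B)$. Then $(Y,B)$ is lc by \cite[Proposition 5.20]{KM}.

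We quote the following from \cite{Am}, \cite{Fu1} and \cite[Proposition 2.1]{Fu2}. All statements can also be found in \cite[Remark 2.3, Theorem 2.7 and Proposition 3.1]{Liu}.

\begin{theorem}[Ambro, Fujino]\label{AF}
Let $X$ be a normal projective variety of dimension $n$ and $\Delta$ an effective $\R$-divisor such that $K_{X}+\Delta$ is $\R$-Cartier.
\begin{enumerate}[(a)]
\item Let $S$ be the union of the non-lc subscheme of $(X,\Delta)$ and of a possibly empty set of lc centres. Give $S$ its natural scheme structure, which is reduced outside the non-lc locus. If $H$ is Cartier and $H-K_{X}-\Delta$ is ample, then $H^{i}(X,\mathcal{I}_{S}(H))=0$ for $i>0$.
\item If $(X,\Delta)$ is lc, every union of lc centres is seminormal.
\item Let $(X,\Delta)$ be lc, $x\in X$, and $H$ an ample $\Q$-Cartier divisor. Assume that $H^{d}\cdot W>(nd)^{d}$ for every irreducible subvariety $W\ni x$ of dimension $d\geq1$. Then there is an effective $\R$-Cartier divisor $\Delta'\equiv sH$ with $0\leq s<1$ such that $(X,\Delta+\Delta')$ is lc near $x$ and has $\{x\}$ as an lc centre.
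\end{enumerate}
\end{theorem}

In particular, (a) gives
\begin{equation}\label{kodaira}
H^{i}(Y_{3},\lambda^{k})=0\quad\text{for }i>0\text{ and }k>n\,.
\end{equation}

\section{Circle bundles}
Let $\widehat{\cD}=\{Z\in\cD^{\bullet}\,|\,(Z,\overline{Z})=1\}$. This is a circle bundle over $\cD$. Each $Z\in\widehat{\cD}$ defines the Hermitian majorant
\[|x|_{Z}^{2}=-(x,\overline{x})+2|(x,Z)|^{2}+2|(x,\overline{Z})|^{2}\]
on $V\otimes\C$. It is positive definite, depends only on the image of $Z$ in $\cD$, and satisfies $|Z|_{Z}=1$ and $|(x,y)|\leq|x|_{Z}|y|_{Z}$. Measuring tangent vectors at $Z$ by $|\cdot|_{Z}$ gives an invariant Riemannian metric $g$ on $\widehat{\cD}$.

The tangent space at $Z$ is $i\R Z\oplus\langle Z,\overline{Z}\rangle^{\perp}$. The circles have length $2\pi$, and the second summand is the horizontal space of the Chern connection of the Petersson metric on $\lambda$. For $u\in\langle Z,\overline{Z}\rangle^{\perp}$ the local section $Z(u)=Z+u-\frac12(u,u)\overline{Z}$ has squared Petersson norm $1-|u|_{Z}^{2}+O(|u|_{Z}^{4})$. Hence the induced metric on $\cD$ has K\"ahler form $\pi c_{1}$, where $c_{1}$ is the Chern form of $\lambda$.

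We give $P=\Gamma\backslash\widehat{\cD}$ the quotient distance. It is a proper metric space on which the circle acts isometrically. For a prime $q>N+1$ let $\mu_{q}$ be the group of $q$-th roots of unity and put
\[\rho=\frac{1}{400\,qm}\,.\]

\begin{lemma}\label{displacement}
We have $\dist(x,\zeta x)\geq\rho$ for all $x\in P$ and all $1\neq\zeta\in\mu_{q}$.
\end{lemma}
\begin{proof}
Otherwise there are $Z\in\widehat{\cD}$, $\gamma\in\Gamma$ and a path $Z_{s}$ of unit speed and length $\delta<\rho$ from $\zeta Z$ to $\gamma Z$. Differentiating the definition gives $\left|\frac{d}{ds}|x|^{2}_{Z_{s}}\right|\leq 8|x|^{2}_{Z_{s}}$. So the majorants along the path differ by a factor of at most $e^{4\delta}$. Since $|\gamma x|_{\gamma Z}=|x|_{Z}$, we obtain, with respect to $|\cdot|_{Z}$,
\begin{equation}\label{near}
\|\gamma\|\leq e^{4\delta}\quad,\quad|\gamma Z-\zeta Z|_{Z}\leq\delta e^{4\delta}\leq2\delta\,.
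\end{equation}
By the Cartan decomposition of $\Orth(2,n)$, the singular values of $\gamma$ are $e^{\pm a},e^{\pm b},1,\dots,1$ with $0\leq a,b\leq4\delta$. By Weyl's inequality the characteristic polynomial of $\gamma$ has Mahler measure at most
\[e^{8\delta}<1+\frac{9}{400N^{2}}<1+\frac{1}{52N\log 6N}\,.\]
A theorem of Blanksby and Montgomery \cite{BM} says that a nonzero algebraic integer of degree at most $N$ whose Mahler measure is below the last number is a root of unity. Thus every eigenvalue of $\gamma$ is a root of unity, necessarily of order at most $m$.

In a suitable orthonormal basis we have $\gamma=\gamma_{0}+T$, where $\gamma_{0}$ is diagonal and $T$ is strictly upper triangular. The entries of $\gamma_{0}$ have modulus one. Comparing Hilbert--Schmidt norms gives
\[\|T\|^{2}\leq\|\gamma\|_{\mathrm{HS}}^{2}-N=4\sinh^{2}a+4\sinh^{2}b\leq(12\delta)^{2}\,.\]
Together with (\ref{near}) this yields $|\gamma_{0}Z-\zeta Z|_{Z}\leq14\delta$. Hence some eigenvalue $\xi$ satisfies $|\xi-\zeta|\leq14\delta$. But $\xi\neq\zeta$ because $\varphi(q)>N$. So $\xi/\zeta$ is a nontrivial root of unity of order at most $qm$, and $|\xi-\zeta|\geq4/(qm)>14\delta$. This is a contradiction.
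\end{proof}

We now fix an irreducible closed subvariety $W\subseteq Y$ of dimension $d\geq1$ which is not contained in the boundary and has $\deg W<1$. We put $D=2d+1$. The prime $q$ has to be adapted to $W$.

\begin{lemma}\label{prime}
There is a prime $q$ with $N+1<q\leq CN\log N$ such that $\deg W$ is a $q$-adic unit.
\end{lemma}
\begin{proof}
Write $\deg W=u/v$ in lowest terms. For an odd prime $\ell$, a component of the preimage of $W$ in $Y_{\ell}$ has integral degree with respect to $\lambda$, and its degree over $W$ divides $|G_{\ell}|$. So $v$ divides $|\operatorname{GL}_{N}(\F_{\ell})|$ for every such $\ell$.

We follow Minkowski's classical argument. For an odd prime $p$ choose $\ell$ to be a primitive root modulo $p^{2}$. Then
\[\operatorname{ord}_{p}(v)\leq\sum_{i\geq0}\left\lfloor\frac{N}{p^{i}(p-1)}\right\rfloor\leq\frac{3N}{p}\,,\]
and the sum vanishes for $p>N+1$. The choice $\ell=3$ gives $\operatorname{ord}_{2}(v)\leq3N$. Hence $\log u<\log v\leq CN\log N$. By Chebyshev's estimates, the product of the primes between $N+2$ and a large enough absolute multiple of $N\log N$ exceeds $u$. One of these primes does not divide $u$, and none divides $v$.
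\end{proof}

Fix such a prime $q$. It does not divide $M$. So we can choose a multiple $k$ of $M$ which is prime to $q$ and for which $\lambda^{k}$ is very ample on $Y$. Choose $F=(F_{0},\dots,F_{d})\in\cM_{k}(\Gamma)^{d+1}$ without common zero on $W$. Let $\cC_{W}\subseteq\cC$ be the preimage of $W$ and put
\[\Sigma=\cC_{W}/\R_{>0}\cong\{x\in\cC_{W}\,|\,|F(x)|=1\}\quad,\quad\Psi=F/|F|\,:\,\Sigma\to S^{D}\subseteq\C^{d+1}\,.\]
The space $\Sigma$ is compact, and its part above $\Gamma\backslash\cD$ is a closed subset of $P$. We let $\zeta\in\mu_{q}$ act on $\C^{d+1}$ by $\zeta^{-k}$. Then $\Psi$ is equivariant and $\mu_{q}$ acts freely on $S^{D}$, hence on $\Sigma$.

The next lemma says that $\Sigma/\mu_{q}$ is essential in Gromov's sense. The use of nerves follows the argument of Schwarz and Karasev recalled in \cite{Na}.

\begin{lemma}\label{essential}
The space $\Sigma/\mu_{q}$ has no finite open cover of multiplicity at most $D$ by sets over which the covering $\Sigma\to\Sigma/\mu_{q}$ is trivial.
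\end{lemma}
\begin{proof}
Let $e$ be the generic value of $e(y)$ on $W$. It divides $M$. The morphism $F:\cC_{W}\to\C^{d+1}\setminus\{0\}$ is finite. It induces a map of degree $k^{d}\deg W$ from $W$ to $\mathbb{P}^{d}$, and a map of degree $k/e$ on a general $\C^{\times}$-orbit. So its degree $k^{d+1}\deg(W)/e$ is prime to $q$. The same holds after dividing both sides by $\mu_{q}$.

The irreducible variety $\cC_{W}/\mu_{q}$ is homeomorphic to $\Sigma/\mu_{q}\times\R$, with second coordinate $\log|F|$. Its Borel--Moore fundamental class gives a class in $H_{D}(\Sigma/\mu_{q},\F_{q})$, which $\Psi$ maps to a nonzero multiple of the fundamental class of the lens space $S^{D}/\mu_{q}$. The latter class remains nonzero in $S^{\infty}/\mu_{q}$. Thus the classifying map $\Sigma/\mu_{q}\to S^{\infty}/\mu_{q}$ is nonzero on $H_{D}(\,\cdot\,,\F_{q})$.

Suppose that a cover as in the statement exists. The sheets above its members form an invariant cover of $\Sigma$, whose nerve $\mathcal{N}$ has dimension at most $D-1$. Different sheets above the same member are disjoint, so $\mu_{q}$ acts freely on $\mathcal{N}$. A partition of unity on $\Sigma/\mu_{q}$ gives an equivariant map $\Sigma\to\mathcal{N}$. Hence the classifying map factors through $\mathcal{N}/\mu_{q}$ up to homotopy. This is impossible, since $H_{D}(\mathcal{N}/\mu_{q},\F_{q})=0$.
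\end{proof}

The \textit{Hausdorff content} $\HC_{D}$ of a subset of a metric space is the infimum of $\sum r_{i}^{D}$ over its countable covers by balls of radii $r_{i}$. It is countably subadditive. Let $A$ be a Borel set in a Riemannian manifold of dimension $D$ and let $f$ be a locally $\Lambda$-Lipschitz map from $A$ to a metric space. Vitali's covering theorem gives
\begin{equation}\label{vitali}
\HC_{D}(f(A))\leq\Lambda^{D}\,\frac{\vol(A)}{\omega_{D}}\quad,\quad\omega_{D}=\frac{\pi^{D/2}}{(D/2)!}\,.
\end{equation}
The following result is proved in \cite{Na}. It sharpens inequalities from \cite{Gu}, \cite{LLNR} and \cite{Pa}.

\begin{theorem}[Nabutovsky]\label{width}
Let $K$ be a compact metric space and $\varepsilon>8D\,\HC_{D}(K)^{1/D}$. Then there is a continuous map from $K$ to a simplicial complex of dimension at most $D-1$ whose fibres have diameter less than $\varepsilon$. Consequently $K$ has a finite open cover of multiplicity at most $D$ by sets of diameter less than $\varepsilon$.
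\end{theorem}

The cusps lie at infinite distance in $P$, so the distance of $P$ does not extend to $\Sigma$. We therefore modify it near the boundary with the help of $\Psi$.

\begin{lemma}\label{model}
There are a compact metric space $K$ with an isometric $\mu_{q}$-action and a continuous equivariant surjection $\Sigma\to K$ such that
\[\HC_{D}(K)\leq2^{D}\deg W\quad\text{and}\quad\dist(z,\zeta z)\geq\rho\quad\text{for all }z\in K\,,\,1\neq\zeta\in\mu_{q}\,.\]
\end{lemma}
\begin{proof}
For $x\in P$ consider the bounded continuous function $\kappa_{x}=\min(\rho,\dist(x,\cdot))$ on $P$. Then $\|\kappa_{x}-\kappa_{y}\|_{\infty}=\min(\rho,\dist(x,y))$. Fix a circle orbit $O\subseteq P$ and put
\[\chi_{R}(x)=\max\big(0,\min(1,R-\dist(x,O))\big)\,.\]
This function is circle-invariant, $1$-Lipschitz and compactly supported. We extend it by zero to the boundary and obtain a continuous map
\[\Theta_{R}\,:\,\Sigma\to C_{b}(P)\oplus\C^{d+1}\quad,\quad x\mapsto\big(\chi_{R}(x)\,\kappa_{x}\,,\,(1-\chi_{R}(x))\,\Psi(x)\big)\,.\]
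The target carries the sum of the two norms. The group $\mu_{q}$ acts on it isometrically, and $\Theta_{R}$ is equivariant. For $\zeta\neq1$, Lemma \ref{displacement} and $|1-\zeta^{-k}|\geq4/q$ give
\[\|\Theta_{R}(x)-\Theta_{R}(\zeta x)\|=\chi_{R}(x)\rho+(1-\chi_{R}(x))\,|1-\zeta^{-k}|\geq\rho\,.\]
We shall take $K=\Theta_{R}(\Sigma)$ for large $R$. It remains to estimate its content.

Choose a component of the preimage of $W$ in $Y_{3}$. Let $\widetilde{W}$ be a resolution of its strict transform in $\overline{X}$ on which the preimage of $E$ has normal crossings, and let $\widetilde{W}^{\circ}$ be the complement of this preimage. Let $\widetilde{\Sigma}\to\widetilde{W}$ be the circle bundle of $\lambda$ and $\widetilde{\Sigma}^{\circ}$ its part above $\widetilde{W}^{\circ}$. Then $\widetilde{\Sigma}$ is a closed manifold of dimension $D$. There is a natural surjection $p:\widetilde{\Sigma}\to\Sigma$, and $\Psi\circ p$ is smooth.

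By \cite[Theorem 3.1 and Proposition 3.4]{Mu} the Petersson metric is good on $\overline{X}$. In particular its connection and curvature forms, written in local frames of $\lambda$ along $E$, have Poincar\'e growth. Goodness is preserved by pullback to $\widetilde{W}$. This has two consequences. First, by \cite[Theorem 1.4]{Mu} applied to $\lambda^{\oplus d}$,
\begin{equation}\label{chern}
\int_{\widetilde{W}^{\circ}}c_{1}^{d}=[\widetilde{W}:W]\,\deg W\,.
\end{equation}
Secondly, let $g^{*}$ be the sum of a smooth metric on $\widetilde{\Sigma}$ and the pullback of a metric of Poincar\'e type on $\widetilde{W}^{\circ}$. Then $(\widetilde{\Sigma}^{\circ},g^{*})$ has finite volume. The metric $g$ is built from the connection form and the curvature, so its pullback is at most a constant multiple of $g^{*}$. It follows that $\Theta_{R}\circ p$ is Lipschitz on $(\widetilde{\Sigma}^{\circ},g^{*})$, with a constant which does not depend on $R$. In particular null sets in $\widetilde{\Sigma}^{\circ}$ contribute no content. We split $\widetilde{\Sigma}$ into three parts.
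\begin{enumerate}[(i)]
\item On $\widetilde{\Sigma}\setminus\widetilde{\Sigma}^{\circ}$ the map $\Theta_{R}\circ p$ agrees with the smooth map $(0,\Psi\circ p)$. This set is a null set, so its image has content zero.
\item The part of $\widetilde{\Sigma}^{\circ}$ where $\chi_{R}\circ p<1$ decreases to the empty set as $R\to\infty$. Its $g^{*}$-volume tends to zero. By (\ref{vitali}), so does the content of its image.
\item Where $\chi_{R}=1$, the map $\Theta_{R}$ is $1$-Lipschitz for the distance of $P$. Over a dense Zariski open subset of $W$, the map $\widetilde{W}^{\circ}\to W$ is a covering whose sheets are immersed in $\Gamma_{3}\backslash\cD$ and are permuted by elements of $G_{3}$. Discard the complement and choose a Borel section of this covering. By (\ref{chern}) its image has volume $\pi^{d}\deg(W)/d!$. We apply (\ref{vitali}) to the circle bundle over this image, with the metric $g$. The content of the image of the third part is therefore at most
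\[\frac{2\pi\cdot\pi^{d}\deg W}{d!\,\omega_{D}}\leq2\sqrt{\pi}\,(d+1)\deg W\,.\]
\end{enumerate}
Since $2\sqrt{\pi}(d+1)<2^{D}$, the assertion holds for large $R$.
\end{proof}

\begin{theorem}\label{degree}
For every arithmetic group and every irreducible closed subvariety $W\subseteq Y$ of dimension $d\geq1$ we have
\[\deg W\geq\big(Cd\,n^{2}\log^{2}n\big)^{-(2d+1)}\,.\]
\end{theorem}
\begin{proof}
If $W$ lies in the boundary, it is a curve. By Lemma \ref{index}, $\lambda^{12}$ descends to a line bundle near $W$, so $\deg W\geq1/12$. If $\deg W\geq1$ there is nothing to prove. In the remaining case we take $q$ from Lemma \ref{prime} and $K$ from Lemma \ref{model}. The quotient $K/\mu_{q}$ also has content at most $2^{D}\deg W$.

Suppose that $16D(\deg W)^{1/D}<\rho/2$. By Theorem \ref{width}, $K/\mu_{q}$ has a finite open cover of multiplicity at most $D$ by sets contained in open balls of radius $\rho/2$. The preimage of such a ball in $K$ is a disjoint union of $q$ balls which are permuted by $\mu_{q}$. The pullback of this cover to $\Sigma/\mu_{q}$ contradicts Lemma \ref{essential}. Hence
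\[\deg W\geq\left(\frac{\rho}{32D}\right)^{D}\,.\]
Finally $\rho^{-1}=400\,qm\leq Cn^{2}\log^{2}n$ by (\ref{landau}) and Lemma \ref{prime}.
\end{proof}

\section{Rings of Modular Forms}
We first construct forms without common zeros. The weight is allowed to depend on the point, so that only the local index $e(y)$ enters and not the least common multiple $M$.

\begin{prop}\label{free}
There is an integer $w\leq Cn^{8}\log^{4}n$, depending only on $n$, such that for every arithmetic group the modular forms of weights $1,\dots,w$ have no common zero on $\cC$.
\end{prop}
\begin{proof}
Put $Q=n^{2}\log^{2}n$. For $1\leq d\leq n$ we have $d^{3}Q^{1/d}\leq Cn^{3}$. Indeed, $Q^{1/d}<3$ if $d\geq\log Q$, and otherwise the left side is at most $Q\log^{3}Q$. By Theorem \ref{degree}, every subvariety $W$ of dimension $d$ satisfies
\[nd\,(\deg W)^{-1/d}\leq Cn\,d^{3}Q^{2+1/d}\leq Cn^{4}Q^{2}\,.\]
So there is an integer $t\leq Cn^{8}\log^{4}n$, depending only on $n$, with $(t\lambda)^{d}\cdot W>(nd)^{d}$ for all $W$.

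Let $y\in Y$. Theorem \ref{AF}(c) gives an effective divisor $\Delta'\equiv st\lambda$ with $s<1$ such that $(Y,B+\Delta')$ is lc near $y$ and has $y$ as an lc centre. By \cite[Proposition 5.20]{KM} and its proof, $(Y_{3},\pi_{3}^{*}\Delta')$ is lc near $\pi_{3}^{-1}(y)$, and every point of this fibre is an lc centre. For $k\geq n+t$ the class
\[k\lambda-K_{Y_{3}}-\pi_{3}^{*}\Delta'\equiv(k-n-st)\lambda\]
is ample. We apply Theorem \ref{AF}(a) to the disjoint union of the fibre and the non-lc subscheme. It shows that the evaluation map
\[\cM_{k}(\Gamma_{3})\to\bigoplus_{y'\in\pi_{3}^{-1}(y)}\lambda^{k}|_{y'}\]
is surjective. It remains surjective on $G_{3}$-invariants, and the target has a nonzero invariant if $e(y)$ divides $k$. Since $e(y)\leq m$, we may take $w=n+t+m$.
\end{proof}

We can now prove the main theorem. Part (a) uses the Koszul complex as in Castelnuovo--Mumford regularity. The passage to syzygies is modelled on invariant theory, compare \cite{De}.

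\begin{proof}[Proof of Theorem \ref{main}]
(a) Write $\cA=\cA(\Gamma)$ and put $b=(n+1)w+n\leq Cn^{9}\log^{4}n$. Choose forms $f=(f_{1},\dots,f_{r})$ of weights $1\leq k_{j}\leq w$ without common zero on $\cC$. For every $k$ their Koszul complex on $Y_{3}$ is exact. Its terms are
\[\mathcal{K}_{j}=\bigoplus_{|J|=j}\lambda^{k-k_{J}}\quad,\quad k_{J}=\sum_{i\in J}k_{i}\,.\]
Split it into short exact sequences. We see that the $i$-th homology of the complex of global sections vanishes if $H^{p}(Y_{3},\mathcal{K}_{i+p+1})=0$ for $1\leq p\leq n$. By (\ref{kodaira}) this holds if $k-(i+n+1)w>n$. Taking $G_{3}$-invariants, we obtain for the Koszul homology of $\cA$
\begin{equation}\label{koszul}
H_{i}(f;\cA)_{k}=0\quad\text{for }k>b+iw\,.
\end{equation}
For $i=0$ this says that every form of weight $k>b$ lies in $\sum_{j}f_{j}\cM_{k-k_{j}}(\Gamma)$. Hence $\beta(\Gamma)\leq b$.

Let $h$ be a minimal homogeneous system of generators and $\mathcal{S}$ the graded polynomial ring on $h$. Minimal generators of the $i$-th syzygies correspond to a basis of $\operatorname{Tor}_{i}^{\mathcal{S}}(\cA,\C)=H_{i}(h;\cA)$. The $f_{j}$ lie in the ideal generated by $h$, so this space is a direct summand of $H_{i}(h,f;\cA)$. There is a spectral sequence
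\[H_{s}(h;H_{j}(f;\cA))\Rightarrow H_{s+j}(h,f;\cA)\,.\]
By (\ref{koszul}), its terms with $s+j=i$ vanish in weights above $sb+b+jw\leq(i+1)b$. This proves (a).

(b) Let $\xi$ be a primitive $m$-th root of unity. Choose a nonzero $a\in\Z[\xi+\overline{\xi}]$ which is positive at exactly one real place. The form $\operatorname{Tr}_{\Q(\xi)/\Q}(ax\overline{y})$ makes $\Z[\xi]$ an even lattice of signature $(2,\varphi(m)-2)$. Adding $N-\varphi(m)$ copies of $A_{1}(-1)$ gives a lattice $L$ of signature $(2,n)$. Multiplication by $\xi$ on the first summand rotates a positive plane with order $m$. So it is an element $\gamma\in\Orth(L)^{+}$ with an eigenvector $Z\in\cD^{\bullet}$ whose eigenvalue has order $m$.

Every form for $\Orth(L)^{+}$ whose weight is not divisible by $m$ vanishes at $Z$. Some generator does not vanish there. Hence $\beta(\Orth(L)^{+})\geq m$, and (b) follows from (\ref{landau}).
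\end{proof}

\section{Cusps}
We begin by comparing the number of generators with the volume.

\begin{prop}\label{volume}
Every arithmetic group satisfies
\[\vol(\Gamma)^{1/((n+1)M)}-1\leq\nu(\Gamma)\leq n^{Cn}\vol(\Gamma)\,.\]
\end{prop}
\begin{proof}
Taking invariants in (\ref{kodaira}) gives $\dim\cM_{jM}(\Gamma)=\chi(Y,\lambda^{jM})$ for $j\geq1$. This is a polynomial in $j$ whose $n$-th difference is $M^{n}\vol(\Gamma)$. Counting monomials in the generators, we get
\[M^{n}\vol(\Gamma)\leq2^{n}\max_{1\leq j\leq n+1}\dim\cM_{jM}(\Gamma)\leq2^{n}(\nu(\Gamma)+1)^{(n+1)M}\,.\]
This proves the first inequality.

The ring $\cA(\Gamma)$ is finite over the subring generated by the forms of Proposition \ref{free}. So there are algebraically independent forms $f_{0},\dots,f_{n}$ of weights $1\leq k_{i}\leq w$. The forms $f_{i}^{k_{0}}f_{0}^{w-k_{i}}$ are algebraically independent as well and have the common weight $l=k_{0}w\leq w^{2}$.

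Hence for every $k\geq1$ the space $\cM_{kl}(\Gamma)$ maps $Y$ rationally onto a nondegenerate projective variety of dimension $n$. Its coordinate ring is a subring of $\bigoplus_{j}\cM_{jkl}(\Gamma)$, so its degree is at most $(kl)^{n}\vol(\Gamma)$. The degree of a nondegenerate variety exceeds its codimension. Therefore
\[\dim\cM_{k}(\Gamma)\leq\dim\cM_{kl}(\Gamma)\leq(kw^{2})^{n}\vol(\Gamma)+n\,.\]
We sum over $k\leq b_{n}$ and use $\vol(\Gamma)\geq n^{-Cn}$, which is Theorem \ref{degree} for $W=Y$.
\end{proof}

\begin{lemma}\label{branches}
If $s$ different boundary curves of $Y$ pass through one zero-dimensional cusp, then $\nu(\Gamma)\geq s$.
\end{lemma}
\begin{proof}
By Theorem \ref{AF}(b), the union of the boundary curves of $Y_{3}$ is seminormal. So is the $\C^{\times}$-bundle above it in $\cC_{3}$, and so is the quotient $S$ of this bundle by $G_{3}$. The surface $S$ is the reduced preimage in $\cC$ of the boundary curves of $Y$.

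Let $(\mathcal{O},\mathfrak{m})$ be the local ring of $S$ at the generic point of the $\C^{\times}$-orbit above the cusp. It is a one-dimensional seminormal ring with at least $s$ minimal primes. Seminormality implies that $\mathfrak{m}$ is the Jacobson radical of the normalization of $\mathcal{O}$, see \cite{Tr}. The normalization has at least $s$ maximal ideals, so $\dim\mathfrak{m}/\mathfrak{m}^{2}\geq s$. On the other hand, $\mathcal{O}$ is a quotient of a localization of a polynomial ring in $\nu(\Gamma)$ variables.
\end{proof}

\begin{lemma}\label{lattice}
Let $n\geq12$. After rescaling the form, $\Gamma$ preserves an even lattice
\[U\perp U\perp S(-1)\]
with the following properties. The $2$-part of $S^{\vee}/S$ has exponent at most $8$. For odd $p$, its $p$-part is elementary of rank $a_{p}\leq N/2$.
\end{lemma}
\begin{proof}
Take $L$ maximal among the $\Gamma$-invariant integral lattices containing the given one. Suppose that the $p$-part of $L^{\vee}/L$ has exponent $p^{j}$ with $j\geq2$. Then adjoining $p^{j-1}$ times this $p$-part gives a larger invariant integral lattice. So each $p$-part is elementary, of rank $a_{p}$ say.

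Passing to $(L^{\vee}\cap p^{-1}L)(p)$ replaces $a_{p}$ by $N-a_{p}$ and does not change the other ranks. We may therefore assume that $a_{p}\leq N/2$ for all $p$. Now pass to the even sublattice, which has index at most $2$. Its discriminant group has the stated properties and needs at most $N/2+2$ generators.

An indefinite even lattice splits off $U$ if its rank exceeds the number of generators of its discriminant group by at least $3$, see \cite[Corollary 1.13.5]{Ni}. Since $N\geq14$, we can apply this twice.
\end{proof}

For an even lattice $S$ of rank $r$ with local densities $\alpha_{p}(S)$ we put
\[\sigma(S)=|\det S|^{(r+1)/2}\,\prod_{j=1}^{r}\pi^{-j/2}\left(\tfrac{j}{2}-1\right)!\ \prod_{p}\alpha_{p}(S)^{-1}\,.\]
If $S$ is definite, then up to an absolute factor $\sigma(S)$ is the mass of its genus, by the Minkowski--Siegel formula \cite{Ki}. If $S$ has signature $(2,n)$ and splits off $U$, then up to an absolute factor $\sigma(S)$ equals $\vol(\Orth(S)^{+})$, see \cite{GHS}.

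\begin{lemma}\label{mass}
For $S$ as in Lemma \ref{lattice} and for the lattices $L_{n}$ of the $A_{1}$-tower we have
\[\log\sigma(S)\geq\tfrac14n^{2}\log n-Cn^{2}\quad,\quad\log\sigma(L_{n})=\tfrac14n^{2}\log n+O(n^{2})\,.\]
\end{lemma}
\begin{proof}
The rank is $r=n-2$ in the first case and $r=n+2$ in the second. By Stirling's formula the product over $j$ is $\exp(\frac14n^{2}\log n+O(n^{2}))$. For the other factors we use the explicit local densities in \cite[Theorem 5.6.3]{Ki}.

At $p=2$ the scales of the Jordan constituents divide $8$. Hence both $\alpha_{2}$ and the $2$-part of $|\det|^{(r+1)/2}$ lie between $e^{-Cn^{2}}$ and $e^{Cn^{2}}$. For odd $p$ let $a$ be the rank of the $p$-part of the discriminant group. There are $s\leq2$ nonzero Jordan constituents, of ranks $r_{i}\in\{r-a,a\}$, and
\[\alpha_{p}=2^{s-1}p^{a(a+1)/2}\prod_{i=1}^{s}\Big((1+\varepsilon_{i}p^{-r_{i}/2})^{-1}\prod_{1\leq j\leq r_{i}/2}(1-p^{-2j})\Big)\,.\]
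Here $\varepsilon_{i}=0$ for odd $r_{i}$ and $\varepsilon_{i}=\pm1$ for even $r_{i}$. The product over the primes with $a=0$ lies between two positive absolute constants. This settles $L_{n}$.

For $S$, each remaining prime has $1\leq a\leq r-1$ and $\alpha_{p}\leq\frac92p^{a(a+1)/2}$. Together with the determinant it contributes a factor of at least $\frac29p^{a(r-a)/2}\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
(a) We may assume that $n\geq12$. Let $L=U\perp U\perp S(-1)$ be as in Lemma \ref{lattice}, and let $u$ be a primitive isotropic vector in the first summand. For every $S'$ in the genus of $S$ we have $U\perp S(-1)\cong U\perp S'(-1)$ by \cite[Corollary 1.13.3]{Ni}. So there is a primitive isotropic plane $J\subseteq L$ with $u\in J$ and $J^{\perp}/J\cong S'(-1)$.

Non-isometric lattices $S'$ give $\Gamma$-inequivalent planes. They therefore give different boundary curves through the cusp of $u$. By Lemma \ref{branches}, $\nu(\Gamma)$ is at least the class number of $S$, which is at least the mass. Lemma \ref{mass} now gives
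\[\log\nu(\Gamma)\geq\tfrac14n^{2}\log n-Cn^{2}\]
for every $\Gamma$. For $\Gamma=\Orth(L_{n})^{+}$, the matching upper bound follows from Proposition \ref{volume} and Lemma \ref{mass}.

(b) By (a), the inequality $\nu(\Gamma)\leq n+r$ bounds $n$. For fixed $n$ it bounds $\vol(\Gamma)$ by Proposition \ref{volume}. Since $\vol(\Gamma)=\int_{\Gamma\backslash\cD}c_{1}^{n}$, it bounds the covolume of the intersection $\Gamma^{\circ}$ of $\Gamma$ with the identity component of $\Orth(V)$.

This component is a simple Lie group of real rank two. By H.-C. Wang's theorem \cite[Theorem 8.1]{WH}, it has only finitely many conjugacy classes of lattices of bounded covolume. Finally, $\Gamma$ lies between $\Gamma^{\circ}$ and the normalizer of $\Gamma^{\circ}$ in $\Orth(V)$. The normalizer is discrete by Borel density, so it contains $\Gamma^{\circ}$ with finite index. This leaves finitely many possibilities for $\Gamma$.
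\end{proof}

\end{document}
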